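\documentclass[10pt]{article}

\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathrm{G}_2}
\newcommand{\ph}{\varphi}
\newcommand{\ps}{\psi}
\newcommand{\eps}{\varepsilon}
\newcommand{\w}{\wedge}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Approximately calibrated cycles and the existence of associative submanifolds}
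\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\ol M$ be a compact manifold with a torsion-free $\G$-structure $\ph$. We show that for every $\eps>0$ it contains a compact embedded $3$-manifold all of whose tangent planes are within $\eps$ of being associative, and that a perturbation $\ph+d\beta$ with $|d\beta|<\eps$ makes this submanifold exactly associative. When the holonomy is $\G$, we determine the rational homology classes whose multiples arise in this way, up to the boundary of a convex cone. This is an analogue in $\G$ geometry of Donaldson's theorem on approximately holomorphic submanifolds. It follows from a general theorem that passes from real calibrated currents to integral cycles with uniformly almost calibrated tangent planes. That theorem also applies to the Cayley calibration.
\end{abstract}

\tableofcontents

\section{Introduction} \label{sec:intro}

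Let $\ol M$ be a compact $7$-manifold with a closed $\G$-structure $\ph$, and let $M\subset \ol M$ be a compact oriented $3$-dimensional submanifold. Each $\G$-structure of the form $\ph+d\beta$ induces a metric, and so assigns a volume $\cV$ to $M$. Cheng, Karigiannis and Madnick~\cite{CKM}, building on work of Arezzo--Sun~\cite{AS} on $J$-holomorphic curves, showed that the critical points of $\cV$ are exactly the structures for which $M$ is associative, up to orientation. They ended by asking whether the ambient structure can be driven to such a critical point.

Behind this question is an existence problem. Associative submanifolds are the objects one hopes to count in the programmes of Donaldson--Segal~\cite{DS} and Joyce~\cite{J2}. The known examples in compact manifolds of holonomy $\G$ come from special features of particular constructions, as in~\cite{J1, CHNP, DPW}. To our knowledge there has been no existence theorem valid in every such manifold, even if the equation need only hold approximately at each point. We prove the following.

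\textbf{Main Theorem.} Let $\ph$ be a torsion-free $\G$-structure on a compact connected manifold $\ol M$.
\begin{enumerate}[(i)]
\item For every $\eps>0$ there are a nonempty compact embedded $3$-manifold $M\subset\ol M$ and a $2$-form $\beta$ with $\|d\beta\|_{C^0}<\eps$, such that \emph{every} tangent plane of $M$ is within $\eps$ of a $\ph$-associative plane, and $M$ is \emph{associative} for the closed $\G$-structure $\ph+d\beta$.
\item Suppose the holonomy is $\G$. Let $\cP\subset H_3(\ol M;\R)$ be the convex cone of classes $\alpha$ whose stable norm equals $\langle[\ph],\alpha\rangle$. Then $\cP$ has nonempty interior. Each rational class in the interior has, for every $\eps$, a positive multiple represented by such an $M$. No class outside $\cP$ has this property.
\end{enumerate}

Thus critical points of $\cV$, for suitable $M$, occur arbitrarily close to every torsion-free structure. The two directions of (ii) are Theorems~\ref{thm:A} and~\ref{thm:B}.

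The model for this result is Donaldson's theorem~\cite{D}, which produces approximately holomorphic submanifolds of a compact symplectic manifold. These become holomorphic after a $C^0$-small change of the almost complex structure. Donaldson obtains them as zero sets of sections of high powers of a line bundle. We know of no bundle that can play this role for associative submanifolds, and our method is different. It gives a general result, Theorem~\ref{thm:general}: under a topological condition on the family of calibrated planes, the existence of a real calibrated cycle with full support implies the existence of branched \emph{integral} cycles that are uniformly almost calibrated.

The closest earlier results for general families of planes control tangent planes \emph{in measure}. Federer~\cite{F} showed that the stable norm is asymptotically achieved by integral cycles. Burago--Ivanov~\cite{BI} and De Rosa--Lei--Young~\cite{DLY} constructed polyhedral chains whose tangent planes have approximately a prescribed distribution. These results permit arbitrary tangent planes on a set of small area, where a large change of $\ph$ would then be needed. Uniform control is available for the wrinkled embeddings of Eliashberg--Mishachev~\cite{EM}, but the orientation reverses along a wrinkle, so half of the sheets have the wrong sign.

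We start from a cycle with sheets of both signs, and remove the negative ones by a Hahn--Banach argument in the spirit of Sullivan~\cite{S}. Sullivan's duality produces real currents. We apply the duality instead to \emph{finite} combinations of smooth sheets that match as germs, so that a positive cycle is a weighted branched manifold, much as in McDuff~\cite{McD}. The dual objects are then families of measures, one on each sheet, with no regularity assumed. The main step, Proposition~\ref{prop:states}, shows that after averaging, every such family is given by a closed differential form.

\begin{rmk} \label{rmk:limits}
The structure $\ph+d\beta$ is torsion-free outside an arbitrarily thin tube around $M$, and its torsion is as small as we like in $L^p$ for any given $p<4$. We do not produce associative submanifolds for $\ph$ itself, and we do not claim that $d\beta$ is small in $C^1$. The submanifold $M$ may be disconnected, and we have no bound on the multiple in (ii).
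\end{rmk}

Section~\ref{sec:main} proves the general theorem and then treats the associative case. Section~\ref{sec:further} discusses other calibrations, tamed structures, and open questions.

\section{Approximately calibrated cycles} \label{sec:main}

In \S\S\ref{sec:prelim}--\ref{sec:branched}, $\ol M$ is a closed connected Riemannian $n$-manifold and $1\le k<n$. We specialize to $\G$-structures in \S\ref{sec:G2}.

\subsection{Preliminaries} \label{sec:prelim}

We identify an oriented $k$-plane with its unit simple $k$-vector. Let $\cG$ be a compact smooth subbundle of the bundle of oriented tangent $k$-planes, with \emph{connected} fibres $\cG_x$. Let $U_\eps$ be the set of planes at distance less than $\eps$ from $\cG$, the distance being measured inside each Grassmannian. This set is open and has connected fibres. An immersion of an oriented $k$-manifold is \emph{$\eps$-directed} if all its tangent planes lie in $U_\eps$.

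\begin{defn} \label{defn:basic}
\leavevmode
\begin{enumerate}[(a)]
\item A current is \emph{positive} if it has the form $T(F)=\int_{\cG}F(\xi)\,d\mu(\xi)$, for a finite measure $\mu\ge0$ on $\cG$. It has \emph{full support} if the image of $\mu$ in $\ol M$ does. If $T$ is closed, it has a class $[T]\in H_k(\ol M;\R)$.
\item We call $\cG$ \emph{framable} if, for every smooth map $c\colon M\to\ol M$ from a closed oriented $k$-manifold, there are orthonormal sections $e_1,\dots,e_k$ of $c^*T\ol M$ with $e_1\w\cdots\w e_k\in\cG$.
\item A \emph{branched $\eps$-directed cycle} is a map from a closed oriented $k$-dimensional pseudomanifold to $\ol M$ that, near each point, is an orientation preserving branched covering of a ball followed by an $\eps$-directed embedding of that ball. \end{enumerate}
\end{defn}

By obstruction theory, $\cG$ is framable if some bundle of frames spanning planes of $\cG$ has $(k-1)$-connected fibres.

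\begin{thm} \label{thm:general}
Suppose that $\cG$ is framable, and let $T$ be a closed positive current with full support. For every $\eps>0$ there is a neighbourhood $\cN$ of $[T]$ in $H_k(\ol M;\R)$ such that each nonzero rational class in $\cN$ has a positive integer multiple represented by a branched $\eps$-directed cycle.
\end{thm}

Fix $\eps$ until the end of \S\ref{sec:branched}. A \emph{sheet} is an $\eps$-directed immersion $\iota\colon D\to\ol M$, where $D\subset\R^k$ is open. For $p=0,1$, let $\Omega^p$ be the real vector space generated by symbols $[\iota,\omega]$, where $\iota$ is a sheet and $\omega$ is a smooth compactly supported $p$-form on its domain. The relations are linearity in $\omega$, and
\begin{equation} \label{eq:relation}
[\iota\circ\tau,\omega]=[\iota,\tau_*\omega]\qquad\text{for every orientation preserving open embedding }\tau\colon D'\to D.
\end{equation}
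These are the compactly supported forms on the non-Hausdorff manifold of germs of sheets; compare~\cite{CM}.

Elements of $\Omega^0$ are \emph{chains}. A chain is \emph{positive} if it is a sum of terms $[\iota,f]$ with $f\ge0$. It is a \emph{cycle} if it is killed by the map $d[\iota,f]=[\iota,df]$. An \emph{$\eps/2$-cycle} is a cycle of the same theory with $\eps/2$ in place of $\eps$.

The formula $\int_D\omega\w\iota^*F$ defines a pairing of $\Omega^p$ with $(k-p)$-forms on $\ol M$. So a chain defines a current, and by Stokes's Theorem a cycle $z$ defines a closed current. We denote its class by $h(z)\in H_k(\ol M;\R)$. Put
\[
\cQ=\Omega^0\big/\{z : dz=0,\ h(z)=0\}.
\]
We write $c\le c'$ if $c'-c$ is equal in $\cQ$ to a positive chain. Observe that a chain equal in $\cQ$ to a cycle is itself a cycle, with the same class.

It is convenient to use linear coordinates. Embed $\ol M$ isometrically in some $\R^N$, and let $\pi\colon O\to\ol M$ be the nearest point projection of a tubular neighbourhood. Let $\wt U$ be the open set of pairs $(y,P)$, with $y\in O$ and $P$ an oriented $k$-plane in $\R^N$, such that $d\pi_y$ maps $P$ isomorphically to a plane in $U_\eps$.

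A \emph{box} consists of Euclidean coordinates $\R^N=\R^k\times\R^{N-k}$ and convex open sets $B\subset\R^k$, $B'\subset\R^{N-k}$ and $W\subset\operatorname{Hom}(\R^k,\R^{N-k})$, such that $(y,\operatorname{graph}A)\in\wt U$ for all $y\in B\times B'$ and $A\in W$. A smooth map $u\colon D\to B'$, with $D\subset B$ open, is \emph{admissible} if $Du$ takes values in $W$. It then defines a sheet $x\mapsto\pi(x,u(x))$, which we also call $u$. Every sheet is locally of this form, up to reparametrization.

\begin{lemma} \label{lemma:compare}
Let $u,v$ be admissible on $D$, let $\chi\in C_c^\infty(D,[0,1])$, and suppose that $w=u+\chi(v-u)$ is admissible. Let $f\ge0$ be equal to $1$ near $\supp\chi$, and let $0\le g\le1$ be supported in the interior of $\{\chi=1\}$. Then $[v,g]\le[u,f]$.
\end{lemma}
\begin{proof}
The sheets $u$ and $w$ agree near $\supp df$, so $[w,f]-[u,f]$ is a cycle. They are homotopic relative to the complement of $\supp\chi$, so this cycle pairs to zero with closed forms. Hence, in $\cQ$, we have $[u,f]=[w,f]\ge[w,g]=[v,g]$.
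\end{proof}

We will always check that $w$ is admissible from the formula
\begin{equation} \label{eq:Dw}
Dw=(1-\chi)Du+\chi Dv+(v-u)\otimes d\chi.
\end{equation}

\begin{lemma} \label{lemma:unit}
There is a positive chain $e$, made of $\eps/2$-directed sheets, such that every chain $c$ satisfies $-Ce\le c\le Ce$ for some $C>0$.
\end{lemma}
\begin{proof}
Fix $x\in\ol M$. Choose an $\eps/2$-directed sheet $\iota_0$ with $\iota_0(p_0)=x$, and $f_0\ge0$ with $f_0(p_0)>0$. Put $e_x=[\iota_0,f_0]$. Call a point $p$ of a sheet $\iota$ \emph{dominated} if $[\iota,g]\le e_x$ for some $g\ge0$ with $g(p)>0$. Call a plane $\xi\in U_\eps$ dominated if every point of every sheet with tangent plane $\xi$ is dominated.

Let $p$ be a dominated point of a sheet, with image $y$ and tangent plane $\xi$. Take a box with origin $y$, with $\R^k=\xi$, and with $W=\{|A|<\kappa\}$. The number $\kappa>0$ can be chosen locally uniformly in $\xi$. Near $p$, the sheet is the graph of some $u$ with $u(0)=0$ and $Du(0)=0$.

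Let $\chi$ be equal to $1$ on the ball $B_s$ and supported in $B_{2s}$, with $|d\chi|\le2/s$. Let $\ell$ be affine, with $|D\ell|<\kappa/10$ and $|\ell(0)|<\kappa s/10$. If $s$ is small, then~\eqref{eq:Dw} shows that $u+\chi(\ell-u)$ is admissible. By Lemma~\ref{lemma:compare}, all points of $B_s$ are dominated points of the sheet $\ell$. If $v$ is tangent to $\ell$ at one of these points, the same argument on a much smaller ball shows that this point is dominated for $v$.

So all planes near $\xi$ are dominated, and these include all planes at $y$ of slope less than $\kappa/10$ over $\xi$. It follows that the set of dominated planes is open, and meets each fibre of $U_\eps$ in a relatively closed set. It contains the tangent plane of $\iota_0$ at $p_0$. The fibres are connected, so it contains the whole fibre over every point of some neighbourhood of $x$.

Cover $\ol M$ by finitely many such neighbourhoods, and let $e$ be the sum of the corresponding $e_x$. The lemma follows because the weights of a chain have compact support.
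\end{proof}

\subsection{Cycles with signs} \label{sec:signed}

If negative weights are allowed, every class is represented. The construction folds a cycle many times over a single small simplex.

\begin{lemma} \label{lemma:signed}
If $\cG$ is framable, every class in $H_k(\ol M;\R)$ is $h(z)$ for some $\eps/2$-cycle $z$.
\end{lemma}
\begin{proof}
By Thom's theorem~\cite{T}, $H_k(\ol M;\R)$ is spanned by classes $c_*[M]$, where $c\colon M\to\ol M$ is a smooth map from a closed oriented $k$-manifold. Fix such a map, and a frame $e_1,\dots,e_k$ as in Definition~\ref{defn:basic}(b). Let $\Delta\subset\R^k$ be a simplex, with barycentric coordinates $t_0,\dots,t_k$ and facets $\Delta_j=\Delta\cap\{t_j=0\}$. Put $a=1/(4k+4)$ and $D=\{t_j>-2a\text{ for all }j\}$. Define
\[
\Phi_R(m,y)=\exp_{c(m)}\Big(R\sum_i y_ie_i(m)\Big),\qquad (m,y)\in M\times D.
\]
Fix $R>0$ so small that every $\Phi_R(m,\cdot)$ is $\eps/4$-directed.

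Take an iterated barycentric subdivision of a smooth triangulation of $M$. Its vertices are labelled by $0,\dots,k$, which defines a simplicial map $M\to\Delta$ that is bijective on each $k$-simplex $\sigma$. Let $s_\sigma\colon\Delta\to\sigma$ be the inverse, and let $o_\sigma=\pm1$ be its orientation sign. If $\sigma$ and $\sigma'$ share a facet lying over $\Delta_j$, then $s_\sigma=s_{\sigma'}$ on $\Delta_j$ and $o_\sigma=-o_{\sigma'}$.

Let $\theta$ be a smooth function that vanishes for $t\le2a$ and is positive for $t>2a$. Let $r\colon\R^k\to\Delta$ be the map with barycentric coordinates $\theta(t_j)/\sum_i\theta(t_i)$. It sends $\{t_j<2a\}$ into $\Delta_j$. Put
\[
\iota_\sigma(y)=\Phi_R\big(s_\sigma(r(y)),y\big),\qquad y\in D.
\]
The derivatives of the $s_\sigma$ tend to zero uniformly under subdivision. So for a fine enough subdivision, every $\iota_\sigma$ is an $\eps/2$-directed immersion. For $\sigma,\sigma'$ as above, $\iota_\sigma=\iota_{\sigma'}$ on $\{t_j<2a\}$.

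Let $f=\prod_j\vartheta(t_j)$, where $\vartheta$ is smooth, vanishes for $t\le-a$, and equals $1$ for $t\ge a$. Then $df=\sum_j\omega_j$, with $\omega_j$ compactly supported in $\{|t_j|\le a\}$. The terms $o_\sigma[\iota_\sigma,\omega_j]$ cancel in pairs, so $z=\sum_\sigma o_\sigma[\iota_\sigma,f]$ is an $\eps/2$-cycle.

Let $F$ be a closed $k$-form. Deforming $R$ to $0$ changes each $\iota_\sigma^*F$ by an exact form $d\eta_\sigma$, where $\eta_\sigma=\eta_{\sigma'}$ on $\{t_j<2a\}$. By the same cancellation, the pairing of $z$ with $F$ does not change. It therefore equals $\sum_\sigma o_\sigma\int f\,r^*s_\sigma^*c^*F$. The integrand is supported where all $t_j\ge2a$, and there $f=1$. The map $r|_\Delta$ preserves each face, so it has degree one. Thus the pairing is $\int_Mc^*F$, and $h(z)=c_*[M]$.
\end{proof}

\subsection{Positive functionals are closed forms} \label{sec:states}

We use the following classical fact~\cite[Theorem 5.20]{Da}: a real function on a space of matrices that is affine along every line of rank one is a linear combination of the minors of all sizes, including the constant $1$. The same holds for a function on a convex open set of matrices. Indeed, such a function is locally affine in each entry, so it is a polynomial, and the hypothesis then holds on the whole space.

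\begin{prop} \label{prop:states}
Let $\lambda$ be a linear functional on $\cQ$ that is nonnegative on positive chains, with $\lambda(e)>0$. Then there is a smooth closed $k$-form $F\not\equiv0$ on $\ol M$, nonnegative on $U_{\eps/2}$, such that
\[
\lambda(z)=\langle[F],h(z)\rangle\qquad\text{for every $\eps/2$-cycle $z$.}
\]
\end{prop}
\begin{proof}
For each sheet $\iota$, the functional $f\mapsto\lambda[\iota,f]$ is given by a positive Radon measure $\lambda_\iota$ on its domain. These measures are compatible with restriction and reparametrization.

\emph{Step 1: continuity.} In the situation of Lemma~\ref{lemma:compare}, we have
\begin{equation} \label{eq:compare}
\lambda_v(K)\le\lambda_u(V)
\end{equation}
whenever $K$ is compact in the interior of $\{\chi=1\}$ and $V\supset\supp\chi$ is open.

Suppose that $v_j\to u$ locally uniformly, and that all the derivatives $Dv_j$ and $Du$ lie in one compact subset of $W$. Let $K\subset V\subset D$, with $K$ compact and $V$ open. By~\eqref{eq:Dw} and~\eqref{eq:compare}, for large $j$ we have both $\lambda_{v_j}(K)\le\lambda_u(V)$ and $\lambda_u(K)\le\lambda_{v_j}(V)$. Hence
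\begin{equation} \label{eq:weak}
\lambda_{v_j}\to\lambda_u\quad\text{weakly.}
\end{equation}
Note that the derivatives $Dv_j$ are not required to converge.

\emph{Step 2: averaging.} Choose an open set $\wt U'$ containing $U_{\eps/2}$, with compact closure in $\wt U$. Let $\rho$ be a smooth probability density on $\R^N$ with $\rho(0)>0$, supported in a ball so small that translation by any of its points maps the closure of $\wt U'$ into $\wt U$. For an immersion $j\colon D\to\R^N$ with tangent planes in $\wt U'$, put
\[
\ol\lambda_j=\int\rho(a)\,\lambda_{\pi\circ(j+a)}\,da.
\]
The integrand is weakly continuous in $a$, by~\eqref{eq:weak}. In Steps 2--4 we use only boxes for $\wt U'$, and write $\ol\lambda_u$ when $j$ is the graph of $u$. Since translates of such boxes are boxes for $\wt U$, the measures $\ol\lambda_u$ also satisfy~\eqref{eq:compare} and~\eqref{eq:weak}.

For $y\in B\times B'$ and $A\in W$, define
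\begin{equation} \label{eq:L}
L(y,A)=\int_{\R^{N-k}}\int_{\R^k}\rho\big((x,Ax+b)-y\big)\,d\lambda_{Ax+b}(x)\,db.
\end{equation}
Here $\lambda_{Ax+b}$ is the measure on the $\wt U$-directed part of the graph of $x\mapsto Ax+b$. This part contains the support of the integrand. The function $L$ is nonnegative and smooth in $y$. It is jointly continuous by~\eqref{eq:weak}.

Let $\ell(x)=Ax+b_0$. The translate of its graph by $a=(a',a'')$ is the graph of $x\mapsto Ax+b$, where $b=b_0+a''-Aa'$. For a test function $g$, therefore,
\[
\int g\,d\ol\lambda_\ell=\int\rho(a)\int g(x-a')\,d\lambda_{Ax+b}(x)\,da.
\]
Replace the variable $a''$ by $b$, and then $a'$ by $x'=x-a'$. We have $a=(x,Ax+b)-(x',\ell(x'))$, so
\begin{equation} \label{eq:affine}
d\ol\lambda_\ell=L\big((x',\ell(x')),A\big)\,dx'.
\end{equation}

\emph{Step 3: the density on an arbitrary sheet.} Let $u$ be admissible, let $\ell$ be tangent to $u$ at $x_0$, and fix $0<\kappa<1$. We have $|u-\ell|=o(s)$ on the ball $B_{2s}$ about $x_0$. Using cutoffs with $|d\chi|\le C/(\kappa s)$ in~\eqref{eq:compare}, we find for small $s$ that
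\[
\ol\lambda_\ell(B_{(1-\kappa)s})\le\ol\lambda_u(B_s)\le\ol\lambda_\ell(B_{(1+\kappa)s}).
\]
Let $s\to0$, and then $\kappa\to0$. By~\eqref{eq:affine}, $\ol\lambda_u$ has the finite density $L((x_0,u(x_0)),Du(x_0))$ at every point $x_0$. A Radon measure with finite density everywhere is absolutely continuous, so
\begin{equation} \label{eq:density}
d\ol\lambda_u=L\big((x,u(x)),Du(x)\big)\,dx.
\end{equation}

\emph{Step 4: the density is a closed form.} This step is the familiar argument that weakly continuous integrands are null Lagrangians. Let $\gamma$ be a smooth $1$-periodic function such that $A+\gamma'(t)\,v\otimes\zeta\in W$ for all $t$. Apply~\eqref{eq:weak} and~\eqref{eq:density} to
\[
v_j(x)=Ax+b+j^{-1}\gamma(j\,\zeta\cdot x)\,v.
\]
We get $L(y,A)=\int_0^1L(y,A+\gamma'(t)\,v\otimes\zeta)\,dt$. Letting $\gamma'$ approximate a function with two values and mean zero, we see that $L(y,\cdot)$ is affine along every segment of rank one in $W$. It is thus a linear combination of minors.

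This means that there is a $k$-form $F$ on $B\times B'$ whose pullback to the graph of any admissible $u$ is $\ol\lambda_u$. A $k$-covector is determined by its values on any open set of planes, and indeed by finitely many of them. So $F$ is unique and smooth.

By the proof of Lemma~\ref{lemma:compare}, the integral of $F$ over a graph is unchanged by compactly supported admissible variations. Taking the first variation at affine graphs gives $dF(V\w P)=0$ for every vector $V$ and every plane $P$ with slope in $W$. Hence $dF=0$.

\emph{Step 5: patching.} For each plane $\xi\in U_{\eps/2}$ at a point $x$, we have obtained a germ at $x$ of a closed form, which computes $\ol\lambda_j$ for immersions $j$ whose tangent planes are near $\xi$. By uniqueness, this germ is locally constant as $\xi$ moves in the fibre. The fibre is connected, so the germ depends only on $x$. Restricting to $\ol M$, we get a global smooth closed form $F$ with
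\[
\ol\lambda_\iota=\iota^*F\qquad\text{for every $\eps/2$-directed sheet $\iota$.}
\]
In particular, $F\ge0$ on $U_{\eps/2}$.

For a chain $c=\sum[\iota_i,f_i]$ of $\eps/2$-directed sheets, put $c_a=\sum[\pi\circ(\iota_i+a),f_i]$. Then $\int\rho(a)\lambda(c_a)\,da$ is the pairing of $c$ with $F$. The function $a\mapsto\lambda(e_a)$ is continuous, nonnegative, and positive at $0$, so $F\not\equiv0$. If $z$ is an $\eps/2$-cycle, then $z_a$ is a cycle, and $h(z_a)=h(z)$ by the homotopy formula. Thus $\lambda(z_a)=\lambda(z)$ for all $a\in\supp\rho$, which gives $\lambda(z)=\langle[F],h(z)\rangle$.
\end{proof}

\begin{prop} \label{prop:positive}
Under the hypotheses of Theorem~\ref{thm:general}, every class in some open neighbourhood $\cN$ of $[T]$ is the class of a positive cycle.
\end{prop}
\begin{proof}
By Lemma~\ref{lemma:signed}, choose an $\eps/2$-cycle $z$ with $h(z)=[T]$. We claim that $z\ge te$ for some $t>0$.

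If $-e\ge0$, this follows from Lemma~\ref{lemma:unit}. Otherwise, $p(c)=\inf\{t\in\R:c\le te\}$ is a finite sublinear function on $\cQ$, with $p(\pm e)=\pm1$. If the claim fails, then $p(-z)\ge0$. The Hahn--Banach Theorem gives a linear functional $\lambda\le p$ with $\lambda(-z)=p(-z)$. It is nonnegative on positive chains, and satisfies $\lambda(e)=1$ and $\lambda(z)\le0$. For the form $F$ of Proposition~\ref{prop:states}, we get
\begin{equation} \label{eq:TF}
T(F)=\langle[F],h(z)\rangle\le0.
\end{equation}

Suppose that $F_x$ vanishes on some $\xi\in\cG_x$. Write the planes near $\xi$ as graphs of matrices $A$. Up to a positive factor, the value of $F_x$ is a linear combination of minors of $A$, and so is a harmonic function of the entries. This function is nonnegative and vanishes at $A=0$, so $F_x=0$. Hence $F$ is strictly positive on $\cG_x$ for all $x$ in the nonempty open set where $F\ne0$. Since $T$ has full support, $T(F)>0$. This contradicts~\eqref{eq:TF} and proves the claim.

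Now choose cycles $z_1,\dots,z_b$ whose classes form a basis of $H_k(\ol M;\R)$. By the claim and Lemma~\ref{lemma:unit}, we have $z+\sum s_iz_i\ge0$ for all sufficiently small $s_i$.
\end{proof}

\subsection{From positive cycles to branched cycles} \label{sec:branched}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $z=\sum_i[\iota_i,f_i]$ be a cycle with all $f_i\ge0$. We cut it into cells, make the weights integral, and glue copies of the cells.

\emph{Cutting.} The identity $dz=0$ follows from finitely many of the defining relations of $\Omega^1$. These involve finitely many sheets and compactly supported forms. Take a cubical grid of mesh $\delta$ in $\R^N$, translated so that all its faces are transverse to all these sheets. In the domain of a sheet, a \emph{cell} is a component of the preimage of a closed cube, and a \emph{wall} is a component of the preimage of a closed facet. Each wall lies in two cells $c^-$ and $c^+$, ordered by the coordinate that is constant on the facet.

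We only need cells near the supports of our finitely many forms. For small $\delta$, these cells are compact manifolds with corners of diameter $O(\delta)$, and the sheet is an embedding near each $c^-\cup c^+$. The \emph{type} of a wall consists of the images in $\ol M$ of the wall and of $c^\pm$, together with the germ of the oriented embedded sheet along the image of $c^-\cup c^+$.

Choose a point $p_c$ in each cell, in a way that depends only on the image of the cell. For each wall, choose a path in $c^-\cup c^+$ from $p_{c^-}$ to $p_{c^+}$, in a way that depends only on its type. For a type $t$, let $J_t(\iota,\omega)$ be the sum of the integrals of $\omega$ over the paths of all walls of type $t$ in $\iota$.

The quantity $J_t$ is linear in $\omega$. For small $\delta$ it also respects each of our finitely many relations~\eqref{eq:relation}, because any $c^-\cup c^+$ that meets $\supp\tau_*\omega$ lies inside $\tau(D')$. Therefore $\sum_iJ_t(\iota_i,df_i)=0$. Put $m_c=f_i(p_c)\ge0$ for each cell $c$ of $\iota_i$. We obtain
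\begin{equation} \label{eq:balance}
\sum_{\text{walls of type }t}m_{c^+}=\sum_{\text{walls of type }t}m_{c^-}\qquad\text{for every type }t.
\end{equation}
So the weighted sum of the cells is a closed current. It is a Riemann sum for $z$, so its class tends to $h(z)$ as $\delta\to0$.

\emph{Gluing.} Only finitely many $m_c$ are nonzero, and~\eqref{eq:balance} is a linear system with integer coefficients. We can therefore approximate $(m_c)$ by a nonnegative rational solution. After clearing denominators, take $m_c$ copies of each cell $c$. By~\eqref{eq:balance}, for each type we can pair the copies of its walls on the $+$ side with those on the $-$ side. Glue each pair by the identification that commutes with the maps to $\ol M$. The result is a closed oriented pseudomanifold $Y$ with a map to $\ol M$.

Let $y\in Y$. Any two cells containing $y$ are joined by a sequence of gluings across walls containing $y$, and each gluing identifies the germs of the two sheets. So all these cells lie, near $y$, in one germ $S$ of a sheet. By transversality, the grid cuts $S$ into the orthants of $\R^j\times\R^{k-j}$ for some $j$. A neighbourhood of $y$ is a finite union of such orthants, with each face glued to a face of an adjacent orthant. It is thus a branched covering of $S$, with branching only over the strata of codimension at least two. Hence $Y$ is a branched $\eps$-directed cycle.

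\emph{Conclusion.} Let $\mathcal R$ be the set of positive rational multiples of the classes of finite disjoint unions of cycles obtained in this way. It consists of rational classes, and is closed under positive rational linear combinations. By Proposition~\ref{prop:positive}, its closure contains the open set $\cN$. So any rational class in $\cN$ is in the interior of a simplex with vertices in $\mathcal R$. Its barycentric coordinates are rational, so it belongs to $\mathcal R$.
\end{proof}

\subsection{Associative submanifolds of manifolds with $\G$-structure} \label{sec:G2}

Now let $n=7$ and $k=3$. Let $\ph$ be a $\G$-structure, with dual $4$-form $\ps$ and cross product $\times$; see~\cite{HL, J1}. Let $\cG$ be the bundle of associative planes, whose fibre $\G/\mathrm{SO}(4)$ is connected. We say \emph{$\eps$-associative} for $\eps$-directed. The associative frames $(e_1,e_2,e_1\times e_2)$ at a point form the Stiefel manifold $V_2(\R^7)$, which is $4$-connected. So $\cG$ is framable.

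\textbf{Note.} In this section $\eps$ is smaller than an absolute constant, and $C$ denotes absolute constants. Constants implied by $O(\cdot)$ may depend on the cycle under consideration.

We first remove the branching. We use the Lüroth--Clebsch theorem in the following form~\cite{BE}. If a connected closed surface is a simple branched covering of $S^2$, then the branch points can be joined in pairs by disjoint arcs so that the monodromy around each arc is trivial.

\begin{lemma} \label{lemma:smooth}
Each branched cycle $Y\to\ol M$ constructed in \S\ref{sec:branched} is homologous to a compact embedded $C\eps$-associative submanifold.
\end{lemma}
\begin{proof}
\emph{Step 1: reduction to simple branching along a link.} The preimage in $Y$ of the codimension two skeleton of the grid is a finite graph with smooth edges. We insert a vertex on any edge that is a circle. Each vertex $v$ has a neighbourhood $N_v$ that is a branched covering of a small ball $B_v$ in its sheet, with $\partial N_v$ connected. Outside the $N_v$, each edge has a thin neighbourhood on which the map to its sheet is modelled on $(t,\zeta)\mapsto(t,\zeta^d)$, with $\zeta$ in a disc.

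If $d\ge2$, replace $\zeta^d$ by $\zeta^d+\eta\chi(|\zeta|)\zeta$, where $\chi$ is a cutoff equal to $1$ near $0$ and $\eta>0$ is small. This map is unchanged near the boundary of the disc, and has $d-1$ simple branch points with distinct images. Each $\partial N_v\to\partial B_v$ is now a simple branched covering.

Join its branch points by arcs as in the Lüroth--Clebsch theorem, and push the arcs into $B_v$. The fundamental group of the complement of these arcs in $B_v$ is the quotient of that of the punctured sphere by the loops around the original arcs. So the covering extends to a simple covering of $B_v$ branched along the arcs. Its total space is a $3$-manifold, and we substitute it for $N_v$. The homology class does not change, because $B_v$ is contractible.

We obtain a closed oriented $3$-manifold $M$ mapping to $\ol M$. Away from a link in $M$, the map is an $\eps$-associative immersion. Near each component of the link, we can choose coordinates in which it is
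\[
(t,\zeta)\mapsto\Phi(t,\zeta^2),
\]
where $\Phi$ is an $\eps$-associative immersion of a solid torus, whose coordinate vectors $e,v_1,v_2$ are orthonormal along the core. (The double covering might be twisted along the longitude. Adding a full twist to the framing removes this.)

\emph{Step 2: removing the branching.} Along the core, $J=e\times(\cdot)$ is a complex structure on $e^\perp$. The vector $e$ together with any complex line in $e^\perp$ spans an associative plane. We have
\[
|v_2-Jv_1|^2=2-2\ph(e,v_1,v_2)\le C\eps^2.
\]
Choose a unit vector field $\nu(t)$ along the core that is orthogonal to $e$, $v_1$ and $Jv_1$. Let $\chi$ be equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. Using $J$ to multiply vectors by complex numbers, replace our map by
\[
(t,\zeta)\mapsto\pi\big(\Phi(t,\zeta^2)+\eta\,\chi(|\zeta|/s)\,\zeta\,\nu(t)\big),\qquad 0<\eta\ll s\ll1.
\]
For $|\zeta|\le s/2$, the $t$-derivative is $e+O(s)$. The $\zeta$-derivative is the complex linear map
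\[
\dot\zeta\mapsto2\zeta\dot\zeta\,v_1+\eta\,\dot\zeta\,\nu,
\]
up to an error of at most $(C\eps+O(s))(4|\zeta|^2+\eta^2)^{1/2}$. This linear map is conformal with factor $(4|\zeta|^2+\eta^2)^{1/2}$, and its image is a complex line. For $s/2\le|\zeta|\le s$, the derivative of the original map has changed by a relative amount $O(\eta/s)$.

So for small $s$, and then small $\eta$, the new map is a $C\eps$-associative immersion homotopic to the old one. Since $3+3<7$, a generic $C^1$-small perturbation of it is an embedding.
\end{proof}

Next we change the ambient structure, by a standard construction in a tubular neighbourhood. The point is that the $C^0$ bound does not depend on the submanifold.

\begin{lemma} \label{lemma:straighten}
Let $M$ be a compact embedded $\eps$-associative submanifold. Given a neighbourhood $V$ of $M$, and numbers $\delta>0$ and $1\le p<4$, there is a $2$-form $\beta$ supported in $V$ such that
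\[
\|d\beta\|_{C^0}\le C\eps,\qquad\|d\beta\|_{W^{1,p}}<\delta,
\]
and $M$ is associative for the $\G$-structure $\ph+d\beta$.
\end{lemma}
\begin{proof}
For $x\in M$, let $P_x$ be the associative plane nearest to $T_xM$. Let $R_x$ be the minimal rotation taking $T_xM$ to $P_x$, and put $A_x=\ph(T_xM)^{1/3}R_x$. Then $A_x^*\ph$ is a $\G$-structure on $T_x\ol M$ for which $T_xM$ is associative. The $3$-form $\eta=A^*\ph-\ph$ is smooth along $M$, satisfies $|\eta|\le C\eps$, and pulls back to zero on $M$.

Write $\eta=\eta_1+\eta_2+\eta_3$, where $\eta_j$ has $j$ normal indices, and extend each $\eta_j$ smoothly to a tubular neighbourhood. Let $E$ be the radial vector field of this neighbourhood, and $r$ the distance to $M$. Put $\beta_0=\sum_j\frac1j\,\eta_j(E,\cdot,\cdot)$. The field $E$ vanishes on $M$, and its derivative there is the normal projection. So Cartan's formula gives $d\beta_0=\eta$ at points of $M$. Moreover,
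\[
|\beta_0|\le C\eps r+O(r^2),\qquad|d\beta_0|\le C\eps+O(r).
\]
Let $\beta=\chi(r/s)\beta_0$, with $\chi$ as in the previous proof. Then $d\beta=\eta$ along $M$, and $|d\beta|\le C\eps+O(s)$ everywhere. Also $|\nabla d\beta|=O(1/s)$, and the support of $\beta$ has volume $O(s^4)$. Take $s$ small.
\end{proof}

From now on, $\ph$ is torsion-free. The average of the associative planes at a point is a $\G$-invariant $3$-vector on which $\ph$ takes the value $1$, so it is the metric dual of $\ph/7$. Hence
\[
T_\ph(F)=\int_{\ol M}F\w\ps
\]
is a positive current with full support. It is closed because $d\ps=0$.

Let $\cP\subset H_3(\ol M;\R)$ be the cone of classes of closed positive currents. The stable norm of a class is the least mass of a closed current representing it~\cite{F}. Since $\ph$ is a closed calibration, $\cP$ is therefore the cone described in the Main Theorem~\cite{HL}. Every nonzero class in $\cP$ pairs positively with $[\ph]$.

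\begin{thm}[Existence] \label{thm:A}
Let $\ph$ be a torsion-free $\G$-structure on a closed connected manifold $\ol M$, and let $T$ be a closed positive current with full support, for example $T_\ph$. For every $\eps>0$ there is a neighbourhood $\cN$ of $[T]$ such that the following hold for each rational class $\alpha\in\cN$.
\begin{enumerate}[(a)]
\item A positive integer multiple of $\alpha$ is represented by a nonempty compact embedded $\eps$-associative submanifold $M$.
\item This $M$ is associative for a closed $\G$-structure $\ph+d\beta$ with $\|d\beta\|_{C^0}<\eps$. The form $\beta$ can be taken to be supported in any given neighbourhood of $M$, with $d\beta$ arbitrarily small in $W^{1,p}$ for any given $p<4$.
\end{enumerate}
If the holonomy is $\G$, then $[T_\ph]$ is an interior point of $\cP$, and every rational class in the interior of $\cP$ satisfies \textup{(a)} and \textup{(b)} for every $\eps>0$.
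\end{thm}
\begin{proof}
Apply Theorem~\ref{thm:general}, Lemma~\ref{lemma:smooth} and Lemma~\ref{lemma:straighten}, with $\eps$ replaced by a small fixed multiple of itself. Since $T(\ph)>0$, we can shrink $\cN$ so that $0\notin\cN$. This proves (a) and (b).

Suppose that the holonomy is $\G$. Then $b_1(\ol M)=0$, and so every harmonic $3$-form has type $\Lambda^3_1\oplus\Lambda^3_{27}$~\cite{J1}. Identify forms with multivectors using the metric. The span of $\cG_x$ is $\G$-invariant, contains $\ph$, and is not a line. It is orthogonal to $\Lambda^3_7$, because $\ps(v,\cdot,\cdot,\cdot)$ vanishes on associative planes. So it equals $\Lambda^3_1\oplus\Lambda^3_{27}$.

Let $d\xi$ be the invariant probability measure on $\cG_x$. The map $\sigma'\mapsto\int_{\cG_x}\sigma'(\xi)\,\xi\,d\xi$ is an automorphism of this span. Hence, for a small harmonic $3$-form $\sigma$, we can write
\[
\ph+\sigma=\int_{\cG_x}\big(7+\sigma'(\xi)\big)\,\xi\,d\xi
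\]
with $\sigma'$ smooth and small. The current $F\mapsto\int F\w\star(\ph+\sigma)$ is therefore positive, and it is closed. By Hodge theory, the classes of these currents fill a neighbourhood of $[T_\ph]$.

Finally, let $\alpha$ be in the interior of $\cP$. For small $s>0$, the class $\alpha-s[T_\ph]$ is represented by a closed positive current $T'$. Then $T=T'+sT_\ph$ has full support and class $\alpha$, so the first part applies.
\end{proof}

The converse is a compactness argument.

\begin{thm}[Necessity] \label{thm:B}
Let $\alpha\in H_3(\ol M;\R)$. Suppose that for every $\eps>0$, some positive multiple of $\alpha$ is represented by a compact submanifold that is either $\eps$-associative for $\ph$, or associative for a $\G$-structure $\ph'$ with $\|\ph'-\ph\|_{C^0}<\eps$. Then $\alpha\in\cP$.
\end{thm}
\begin{proof}
In the second case the submanifold is $C\eps$-associative for $\ph$. So there are $\eps_j$-associative submanifolds $M_j$, with $\eps_j\to0$ and $[M_j]=N_j\alpha$. Let $\mu_j$ be $1/N_j$ times the volume measure of $M_j$, lifted to the Grassmann bundle by the tangent planes. For large $j$ we have $\ph\ge\frac12$ on these planes, so $\mu_j$ has mass at most $2\langle[\ph],\alpha\rangle$. A subsequence converges weakly to a measure supported on $\cG$. This measure defines a closed positive current in the class $\alpha$.
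\end{proof}

Since $\cN$ contains rational classes, Theorems~\ref{thm:A} and~\ref{thm:B} together prove the Main Theorem.

\section{Further observations} \label{sec:further}

\subsection{Other calibrations} \label{sec:other}

Theorem~\ref{thm:general} applies in each of the following cases.
\begin{enumerate}[{$[$}1{$]$}]
\item \emph{Cayley planes, for a torsion-free $\mathrm{Spin}(7)$-structure.} A Cayley frame is determined by its first three vectors, and $V_3(\R^8)$ is $4$-connected.
\item \emph{Special Lagrangian planes in a Calabi--Yau threefold.} The frames form a copy of $\mathrm{SU}(3)$, which is $2$-connected.
\item \emph{Complex $p$-planes in a Kähler manifold of complex dimension $m\ge2p$.} The unitary $p$-frames form $\mathrm U(m)/\mathrm U(m-p)$, which is $2(m-p)$-connected.
\end{enumerate}
In each case the average of the calibrated planes is a positive multiple of the calibration form $\mu$, which is parallel. So $F\mapsto\int F\w\star\mu$ is a closed positive current with full support, when the manifold is compact.

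In particular, every compact torsion-free $\mathrm{Spin}(7)$-manifold contains branched integral cycles all of whose tangent planes are within $\eps$ of being Cayley. In case [2] the cycles are almost special Lagrangian in the same sense, but they need not be exactly Lagrangian.

\subsection{Minimizers of the volume functional and tamed structures} \label{sec:tamed}

Let $M$ and $\ph'=\ph+d\beta$ be as in Theorem~\ref{thm:A}. Every closed $\G$-structure in the class $[\ph]$ gives $M$ a volume of at least $\int_M\ph$, and $\ph'$ attains this bound. So $\ph'$ is a global minimizer of the functional $\cV$ of~\cite{CKM}.

In the counting theories of~\cite{DS, J2}, associative submanifolds are defined by a closed $4$-form of $\G$ type, and a closed $3$-form that is positive on associative planes provides the volume bound. Our submanifolds occur in that setting as well. In the proof of Lemma~\ref{lemma:straighten}, replace $\eta$ by $A^*\ps-\ps$, which pulls back to zero on $M$ for dimensional reasons. The same construction gives a $3$-form $\gamma$ with $\|d\gamma\|_{C^0}\le C\eps$, such that $M$ is associative for $\ps+d\gamma$. For small $\eps$, the original $\ph$ is positive on all the associative planes of $\ps+d\gamma$.

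\subsection{Future questions} \label{sec:future}

\begin{itemize}
\item Can the submanifolds of Theorem~\ref{thm:A} be corrected so as to be associative for $\ph$ itself, or for a $C^\infty$-small perturbation of it? A first step would be an effective form of Proposition~\ref{prop:positive}, bounding the multiple and the curvature of $M$ in terms of $\eps$.
\item What happens for rational classes on the boundary of $\cP$? The inequality $T(F)>0$ can fail when $T$ does not have full support.
\item Our theorem does not cover the coassociative case. The adapted frames form a copy of $\G$, and $\pi_3(\G)\ne0$. Framability was used only in Lemma~\ref{lemma:signed}, so a version of that lemma without frames would suffice to give branched almost coassociative cycles.
\item Can the branched almost Cayley cycles of \S\ref{sec:other} be made smooth? The branch locus is then a surface. The normal field $\nu$ in Lemma~\ref{lemma:smooth} may be forced to vanish somewhere, so further local models are needed.
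\end{itemize}

\end{document}
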